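\documentclass[leqno]{amsart}
\usepackage[text={6in,9in}, centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cond}{\mathfrak{c}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\lap}{\lessapprox}

\begin{document}
\title{Subconvexity for Rankin-Selberg $L$-functions of forms of the same level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\pi'$ be cusp forms on $\GL(n)$ and $\GL(n')$ whose levels are bounded powers of the same prime $P$, with $\pi'$ tempered. We prove subconvexity bounds for $L(\tfrac12,\pi\otimes\pi')$ when $n'\geqslant 2$, $\pi'$ is Steinberg at $P$ and the conductor of the convolution is not the least possible. We also prove them when $n\geqslant 3$, $\pi$ is Steinberg and $\pi'$ has Iwahori level and smaller degree. This covers $\Sym^af\otimes\Sym^bg$ for holomorphic newforms of the same prime level and all $a>b\geqslant 1$. The bounds follow from a non-concentration theorem for Eisenstein series of large rank.
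\end{abstract}

\maketitle

\section{Introduction and statement of results}

On $\GL(2)\times\GL(2)$, level aspect subconvexity is well understood as long as the two forms ramify differently. When one form is fixed, it goes back to Kowalski-Michel-VanderKam \cite{KMV} and was settled by Michel-Venkatesh \cite{MV}. Holowinsky-Munshi \cite{HM} let both forms vary, with co-prime levels $M$ and $P\sim M^\eta$, $0<\eta<2/21$. They drew attention to forms of the same level as an important case which they could not reach. Hu-Michel-Nelson \cite{HMN} have since allowed joint ramification, provided the conductor of the convolution exceeds that of one of the two self-convolutions by a power.

Much less is known in higher rank. Kumar-Munshi-Singh \cite{KMS} treat $\GL(3)\times\GL(2)$ for two different prime levels in a restricted range. The results of Nelson \cite{Ne}, Marshall \cite{Mar} and Hu-Nelson \cite{HN} hold in every rank, but require that the conductor does not drop. Of these three, only \cite{HN} allows the ramified prime to vary, and it requires even depth. For general convolutions one has the logarithmic saving of Soundararajan-Thorner \cite{ST}.

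In this paper we obtain a power saving, in arbitrary ranks, for pairs of forms which both vary and which ramify at the same prime. The typical example has Steinberg ramification, so that the conductor does drop.

\subsection{Cusp forms on $\GL(n)$}
By a cusp form we mean a unitary cuspidal automorphic representation $\pi$ of $\GL_n(\A)$, where $\A$ is the adele ring of $\Q$. Archimedean components are fixed throughout and implied constants may depend on them. Each local component of $\pi$ is induced from essentially square-integrable representations, which we call its \emph{blocks}. By \cite{LRS} and \cite{MS}, the blocks become unitary after a twist by $|\det|^s$ with
$$
|s|\leqslant \tfrac12-\vartheta,\qquad \vartheta:=1/(n^2+1).
$$
One calls $\pi$ \emph{tempered} if all blocks at all places are unitary. We write $\St_j$ for the Steinberg representation of $\GL_j(\Q_P)$, and we call its unramified twists \emph{Steinberg blocks of size $j$}. The representation $\pi_P$ has an Iwahori-fixed vector exactly when all of its blocks are Steinberg.

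Let $f$ be a holomorphic newform of prime level $P$ and trivial nebentypus. By Newton-Thorne \cite{NT} and Deligne's bound, $\Sym^af$ is a tempered cusp form on $\GL(a+1)$. It is unramified outside $P$, and at $P$ it is a single Steinberg block.

\subsection{Rankin-Selberg convolutions of forms ramified at the same prime}
Let $\pi$ and $\pi'$ be cusp forms on $\GL(n)$ and $\GL(n')$, and let $\mathcal Q$ be the conductor of $L(s,\pi\otimes\pi')$. The convexity bound (see \cite{Li}) is
$$
L(\tfrac12,\pi\otimes\pi')\ll_\varepsilon\mathcal Q^{1/4+\varepsilon}.
$$
Write $\cond$ for the conductor exponent at $P$. It is additive over blocks. One has $\cond(\St_i\otimes\St_j)=ij-\min(i,j)$, while $\cond(\sigma\otimes\St_j)=j\cond(\sigma)\geqslant j\deg\sigma$ for any block $\sigma$ which is not Steinberg.

Fix an integer $e\geqslant 2$. Suppose that $\pi'$ is unramified outside $P$ and that $\pi'_P$ consists of Steinberg blocks of size at most $e$. Let $M$ be the part of the conductor of $\pi$ which is prime to $P$, and set
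$$
D:=MP^{\cond(\pi_P\otimes\St_e)/e}.
$$
The formulae above give $D\geqslant P^{n(1-1/e)}$ and $\mathcal Q\leqslant D^{n'}$. Moreover $\mathcal Q=D^{n'}$ if all blocks of $\pi'_P$ have size $e$, or if $\pi_P$ has no Steinberg block of size less than $e$.

\subsection{Main results}

\begin{theorem}[Subconvexity]
Fix $n,n'\geqslant 1$, $e\geqslant 2$ and a rational number $\kappa>n(1-1/e)$. There exists $\delta>0$ with the following property. Let $\pi'$ be a tempered cusp form on $\GL(n')$, unramified outside a prime $P$, such that $\pi'_P$ consists of Steinberg blocks of size at most $e$. Let $\pi$ be any cusp form on $\GL(n)$ with $P^{\kappa-\delta}\leqslant D\leqslant P^{\kappa+\delta}$. Then
$$
L(\tfrac12,\pi\otimes\pi')\ll D^{n'/4-\delta}.
$$
\end{theorem}

When both levels are powers of $P$, the rationality condition is automatic.

\begin{corollary}[Same level]
Let $\pi$ and $\pi'$ be cusp forms on $\GL(n)$ and $\GL(n')$ whose conductors are powers of $P$ with bounded exponents, and let $\pi'$ be tempered. There exists $\delta>0$, depending only on $n$, $n'$ and the bound on the exponents, such that
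$$
L(\tfrac12,\pi\otimes\pi')\ll\mathcal Q^{1/4-\delta}
$$
in each of the following cases.
\begin{itemize}
\item[(a)] $n\geqslant 3$, $\pi_P$ is a Steinberg block, and $\pi'_P$ consists of Steinberg blocks of size less than $n$.
\item[(b)] $n'\geqslant 2$, $\pi'_P$ is a Steinberg block, and $\mathcal Q$ exceeds its least possible value $P^{n(n'-1)}$.
\end{itemize}
\end{corollary}

\begin{proof}
In (a) take $e=n-1$ and $\kappa=n-1$. In (b) take $e=n'$; only finitely many $\kappa$ occur. In both cases $\mathcal Q=D^{n'}$.
\end{proof}

Case (b) places no other restriction on $\pi_P$. For example, $\pi'$ may be a holomorphic newform on $\Gamma_0(P)$ and $\pi$ any cusp form on $\GL(n)$ of conductor $P$ with non-trivial nebentypus. Case (a) gives the following.

\begin{corollary}[Symmetric powers]
Let $f$ and $g$ be holomorphic newforms of fixed weights, trivial nebentypus and the same prime level $P$. For $a>b\geqslant 0$ with $a\geqslant 2$, there exists $\delta=\delta(a,b)>0$ such that
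$$
L(\tfrac12,\Sym^af\otimes\Sym^bg)\ll P^{a(b+1)/4-\delta}.
$$
\end{corollary}

For $b\geqslant 1$ we know of no earlier power saving. The case $(a,b)=(2,0)$ is equivalent to subconvexity for $L(\tfrac12,f\otimes f)$. That bound was announced, by a different method, in the preprint \cite{Mu}. Mitra \cite{Mi} treats symmetric squares of level $P^2$ forms whose conductor does not drop.

Theorem 1 also applies in the setting of \cite{HM}. Take $e=n'$ and $\kappa=n(1-1/e)+1/\eta$.

\begin{corollary}[Co-prime levels]
Let $\pi'$ be a tempered cusp form on $\GL(n')$, $n'\geqslant 2$, which is a Steinberg block at $P$ and unramified elsewhere. Let $\pi$ be any cusp form on $\GL(n)$ of conductor $M$ prime to $P$. For every rational $\eta>0$ there exists $\delta>0$ such that $L(\tfrac12,\pi\otimes\pi')\ll\mathcal Q^{1/4-\delta}$ whenever $M^{\eta-\delta}\leqslant P\leqslant M^{\eta+\delta}$.
\end{corollary}

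\begin{remark}
The method fails at the endpoint $\kappa=n(1-1/e)$. In particular we do not treat two Steinberg forms of equal degree, such as two distinct newforms on $\Gamma_0(P)$. In Corollary 3 we reach an open dense set of exponents, but not every real $\eta$. The savings are small and we have not computed them.
\end{remark}

The proof represents a high power of $L(\tfrac12,\pi\otimes\pi')$ as a Rankin-Selberg integral on $\GL(m)\times\GL(r)$, for Eisenstein series $E$ and $E'$ induced from copies of $\pi'$ and $\tilde\pi$. Since $\kappa$ is rational, we can choose $m$ and $r$ so that the trivial estimate for this integral is exactly the convexity bound. The inequality $\kappa>n(1-1/e)$ lets us take $m\geqslant r+3$. The integral then sees only the part of $E$ which is invariant under a group of transvections $1+tX$, where $X$ is a rational matrix of rank one and small height. We show that this part is small.

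We take $E$ with values in a representation $(\rho,\mathcal V)$ of $\GL_m(\F_P)$. For $g\in\GL_m(\A)$ and a rational nilpotent matrix $X$ of rank one, let $\bar X$ be the reduction of a primitive multiple of $g_P^{-1}Xg_P$, and set
$$
\mathsf p_X(g):=\frac1P\sum_{t\in\F_P}\rho(1+t\bar X).
$$
The height $\hgt(g)$ and the $R$-transvections, which are certain $X$ of height at most $R$, are defined in \S2.2. The series $E$ is defined in \S2.3 and has mass $O(P^\varepsilon)$ on the region $\hgt(g)\leqslant P$.

\begin{theorem}[Non-concentration]
Let $C>0$, and let $R=P^\alpha$ with $\alpha>0$ fixed and sufficiently small in terms of $C$ and $m$. Then
$$
\int_{\hgt(g)\leqslant R}\sum_X\|\mathsf p_X(g)E(g)\|^2\,dg\ll R^{-C},
$$
where $X$ runs over the $R$-transvections at $g$.
\end{theorem}

Several ideas used here have earlier sources. Summing over a whole $K$-type follows Bernstein-Reznikov \cite{BR}, and the use of an Eisenstein series to produce a power of an $L$-function is as in \cite{Ne}. Theorem 2 is a relative of the entropy bound of Bourgain-Lindenstrauss \cite{BL}, with an induction on dimension as in Shem-Tov and Silberman \cite{SS}. Our treatment of parabolic subgroups adapts Soundararajan's argument against escape of mass \cite{So}.

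\section{Preliminaries}

Let $G_j=\GL_j$, let $N_j$ be the upper unitriangular subgroup, and let $A_j$ be the stabilizer of the row vector $\e_j=(0,\dots,0,1)$. We embed $G_r$ in the upper left corner of $G_j$. The standard character $\psi$ of $\A/\Q$ is extended to $N_j$ as usual, and $\mathcal W(\cdot)$ denotes the $\psi$-Whittaker model. Measures are right invariant and give integral points volume one.

We assume that $P$ is large. We write $x\lap y$ for $x\ll_\varepsilon P^\varepsilon y$. The letter $B$ denotes a constant depending only on the ranks, not necessarily the same at each occurrence.

\subsection{Whittaker functions at $P$}
Here all groups are over $\Q_P$, $K=G_j(\Z_P)$, and $e$ divides $j$. Set
$$
a_j:=\diag(P^{-y_j},\dots,P^{-y_1}),\quad y_i:=i-\lceil i/e\rceil,\qquad \Delta_j:=|\det a_j|=P^{j^2(1-1/e)/2}.
$$
Unipotent representations of $G_j(\F_P)$ correspond to Schur functions, with parabolic induction corresponding to multiplication and Steinberg representations to columns \cite{Ze}. Let $\rho_j$ correspond to the rectangle with $e$ rows and $j/e$ columns. Pieri's rule and the hook formula give the following facts.

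\begin{itemize}
\item[(i)] $\rho_j$ has dimension $\asymp\Delta_j$ and occurs in $\Sigma_j:=\St_e\times\dots\times\St_e$. It has a vector fixed by the parabolic subgroup with $e$ diagonal blocks of size $j/e$.
\item[(ii)] A tempered representation containing $\rho_j$ either consists of Steinberg blocks of size $e$, or contains a unipotent representation of dimension $\ll\Delta_j/P$.
\item[(iii)] Let $\mathcal T_j$ be the $\rho_j$-isotypic part of the functions in $L^2(N_j\backslash G_j,\psi)$ supported on $N_ja_jK$. Then $\mathcal T_j\cong\rho_j$. If $e\mid r$, $r\leqslant j$ and $a_j=a_rb$, then $h\mapsto f(hb)$ lies in $\mathcal T_r$ for each $f\in\mathcal T_j$.
\end{itemize}
For (iii), note that $x\mapsto\psi(a_jxa_j^{-1})$ is a character of $N_j(\F_P)$ which is non-degenerate on each diagonal $e\times e$ block and trivial between blocks. Taking coinvariants for one such block removes one column from the rectangle.

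Let $\tau$ be irreducible, generic and unitary. For $W\in\mathcal W(\tau)$ and a Schwartz function $\Phi$ on $\Q_P^j$, put
$$
[W,\Phi](h):=W(h)\Phi(\e_jh)|\det h|^{1/2}.
$$
By \cite{Be}, the norm $\|W\|^2=\int_{N_j\backslash A_j}|W|^2$ is $G_j$-invariant. Hence $W\otimes\Phi\mapsto[W,\Phi]$ is an isometry into $L^2(N_j\backslash G_j,\psi)$, up to a constant $\asymp1$. Its image contains all locally constant functions of compact support modulo $N_j$, because the Kirillov model contains all such functions on $A_j$. Let $\Phi_0$ be the indicator function of $\Z_P^j$.

\begin{lemma}
If $W$ lies in the copy of $\rho_j$ in $\mathcal W(\Sigma_j)$, then all but a proportion $O(1/P)$ of $\|[W,\Phi_0]\|^2$ comes from $N_ja_jK$.
\end{lemma}

\begin{proof}
By (i) and Schur's lemma, we may suppose that $W$ is fixed by the stabilizer of the norm $\max_i|x_i|P^{-\beta_i}$, where the $\beta_i$ run $j/e$ times through $0,1/e,\dots,1-1/e$. After multiplying $h$ on the left by an element of $N_j$, its rows are orthogonal for this norm. Let their norms, from the bottom up, be $P^{u_1},\dots,P^{u_j}$. If $[W,\Phi_0](h)\neq0$ then $u_1\leqslant0$, and equivariance under the simple root subgroups forces $u_{i+1}-u_i\leqslant1-1/e$. Since $\log_P|\det h|=\sum u_i+\sum\beta_i$, we get $|\det h|\leqslant\Delta_j$. Equality requires $u_i=(i-1)(1-1/e)$. Then $\lceil u_i\rceil=y_i$ and $h\in N_ja_jK$.

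It follows that
$$
L(s,\Sigma_j\otimes\Sigma_j)^{-1}\int_{N_j\backslash G_j}|W(h)|^2\Phi_0(\e_jh)|\det h|^s\,dh
$$
is a Laurent polynomial in $P^s$ with no term beyond $\Delta_j^s$. The same holds for the dual integral. The local functional equation \cite{JPSS} has conductor $\Delta_j^2$, so the polynomial is a multiple of $\Delta_j^s$. At $s=1$, the top term of the integral therefore has relative size $L(1,\Sigma_j\otimes\Sigma_j)^{-1}=1+O(1/P)$.
\end{proof}

Any $f\in\mathcal T_j$ is a finite sum $\sum[W_i,\Phi_i]$ with $W_i\in\mathcal W(\tau)$ and $\Phi_i$ supported on $\Z_P^j$. For an integer $c\geqslant0$, let $f^{\tau,c}$ be obtained by averaging each $\Phi_i$ over the cosets of $P^c\Z_P^j$. The map $f\mapsto f^{\tau,c}$ is well defined and $K$-equivariant.

\begin{lemma}
Suppose that the blocks of $\tau$ satisfy the bound of \S1.1 and that
$$
c:=\cond(\tau\otimes\St_e)/e-j(1-1/e)
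$$
is an integer. Then $\|f-f^{\tau,c}\|\ll P^{-\vartheta}\|f\|$ for all $f\in\mathcal T_j$.
\end{lemma}

\begin{proof}
For $\sigma$ tempered, let $\hat f(\sigma)$ be the functional $W'\mapsto\int_{N_j\backslash G_j}fW'$ on the $\bar\psi$-Whittaker model of $\sigma$, normed as above. The Whittaker-Plancherel formula (\cite{De}, \cite[\S2.14]{BP}) states that, up to a constant $\asymp1$,
$$
\|f\|^2=\int\|\hat f(\sigma)\|^2\,d\mu(\sigma),
$$
where $\mu$ is the Plancherel measure. It holds for Harish-Chandra Schwartz functions, and these include all $[W,\Phi]$.

Let $f\in\mathcal T_j$. Since $|\det|=\Delta_j$ on its support, Cauchy-Schwarz and the isometry above give $\|\hat f(\sigma)\|^2\ll\Delta_j^{-1}\|f\|^2$. The $\sigma$ which contain a given $K$-type have measure at most its dimension. So by (ii), all but $O(1/P)$ of the mass of $\hat f$ lies on representations $\sigma=\St_e\chi_1\times\dots\times\St_e\chi_{j/e}$ with unramified $\chi_i$. For these, the local $L$-factors at $1/2$ are $1+O(P^{-\vartheta})$, and twisting by $\chi_i$ multiplies an $\epsilon$-factor by $\chi_i(P)$ raised to the conductor exponent. Hence
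\begin{equation}\label{gamma}
\gamma(\tfrac12,\tau\otimes\sigma)=\zeta\,\omega_\sigma(P)^c\,\gamma(\tfrac12,\Sigma_j\otimes\sigma)+O(P^{-\vartheta}),
\end{equation}
where $\omega_\sigma$ is the central character, and $\zeta$ has modulus one and does not depend on $\sigma$.

Define
$$
\mathcal F_\tau[W,\Phi](h):=W(h)\hat\Phi(h^{-1}\,{}^t\e_1)|\det h|^{-1/2}.
$$
By the local functional equation, $\mathcal F_\tau$ multiplies the transform at $\sigma$ by $\omega_\sigma(-1)^{j-1}\gamma(\tfrac12,\tau\otimes\sigma)$. In particular it is an isometry. Put $f_1(h)=f(P^{-c}h)$. Then \eqref{gamma} gives $\|\mathcal F_\tau f-\zeta\mathcal F_{\Sigma_j}f_1\|\ll P^{-\vartheta}\|f\|$.

By Lemma 1, $f_1$ is within $O(P^{-1/2}\|f\|)$ of some $[W,\Phi]$ with $W\in\mathcal W(\Sigma_j)$ and $\Phi$ the indicator function of $P^c\Z_P^j$. So $\mathcal F_\tau f$ is within $O(P^{-\vartheta}\|f\|)$ of a function supported where $\|h^{-1}\,{}^t\e_1\|\leqslant P^c$. The restriction of $\mathcal F_\tau f$ to this set is $\mathcal F_\tau f^{\tau,c}$.
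\end{proof}

\subsection{Lattices and Gelfand-Graev vectors}
Choose a positive multiple $k$ of $e$ such that
\begin{equation}\label{ranks}
r:=nk,\qquad m:=\frac{k\kappa}{1-1/e},\qquad k':=\frac m{n'}
\end{equation}
are integers with $e\mid m$, $k'\geqslant3$ and $m\geqslant r+3$. This is possible by the hypothesis on $\kappa$. Write $G=G_m$. Unmarked integrals are over $\R_{>0}G(\Q)\backslash G(\A)$, and all our functions transform under $\R_{>0}$ by a unitary character.

For $g\in G(\A)$, let $\Lambda_g$ be the lattice of row vectors $v\in\Q^m$ with $vg_q\in\Z_q^m$ for all primes $q$. We give it the length $|v|$ obtained by scaling $\|vg_\infty\|$ to covolume one. The dual lattice $\Lambda_g^*$ consists of column vectors. The \emph{height} $\hgt(g)$ is the ratio of the last and first successive minima of $\Lambda_g$. For a subspace $0\neq V\neq\Q^m$, let $U_V$ be the abelian group of matrices acting trivially on $V$ and on $\Q^m/V$.

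Let $\ell_1,\ell_2\ll\log P$ be the two least odd primes not dividing $PM$. Powers of them are absorbed by $\lap$. We call $v\in\Lambda_g$ \emph{admissible} if $vg_{\ell_1}$ reduces to a non-zero multiple of $\e_m$ modulo $\ell_1$. We call $w\in\Lambda_g^*$ admissible if $g_{\ell_2}^{-1}w$ reduces to a non-zero multiple of ${}^t\e_1$ modulo $\ell_2$. A subspace is admissible if it contains an admissible $v$ or is annihilated by an admissible $w$. An \emph{$R$-transvection at $g$} is a matrix $X=wv$, taken up to scalars, where $v$ and $w$ are primitive and admissible, $vw=0$ and $|v||w|\leqslant R$.

Let $\ell\in\{\ell_1,\ell_2\}$ and $d_\ell=\diag(\ell^{1-m},\dots,\ell^{-1},1)$. Let $I\subset G(\Z_\ell)$ be the inverse image of $N_m(\F_\ell)$, with the character $\chi(x)=\psi(\sum_ix_{i,i+1}/\ell)$. A \emph{Gelfand-Graev vector} is a vector which transforms under $I$ by $\chi$. Every generic unramified representation contains one, say $W$. The restriction of $W(\,\cdot\,d_\ell)$ to $A_m$ is non-zero, by the injectivity of the Kirillov model. Equivariance under the columns of $I$, taken from right to left, shows that it is supported on the matrices $xd_\ell yd_\ell^{-1}$ with $x\in N_m$ and $y\equiv1\pmod\ell$ lower triangular. We normalize $W(d_\ell)=1$.

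Part (b) of the next lemma is a form of the disjointness of Whittaker and symplectic models \cite{HR}.

\begin{lemma}
Let $f$ be a function on $G(\Q_\ell)$ which transforms on the right by $(I,\chi)$ and is left invariant under a subgroup $H$. Then $f(g)=0$ in each of the following cases.
\begin{itemize}
\item[(a)] $H=U_V(\Q_\ell)$, and the reduction of $Vg$ contains $\e_m$ or is annihilated by ${}^t\e_1$.
\item[(b)] $H$ is the group of a non-degenerate alternating form.
\end{itemize}
\end{lemma}

\begin{proof}
We need an element of $I\cap g^{-1}Hg$ on which $\chi\neq1$.

(a) Conjugating by $N_m(\F_\ell)$, we may assume that the reduction is spanned by some of the $\e_i$. By hypothesis, it contains $\e_{i+1}$ but not $\e_i$ for some $i$. Take a lift of a non-trivial element of the root subgroup $(i,i+1)$.

(b) Let $\beta$ be the matrix of the form preserved by $g^{-1}Hg$, scaled to be primitive. Choose $j<i$ with $\beta_{ji}$ a unit, first minimizing $i+j$ and then $i-j$. With matrix units $\e_{ab}$, put $y=(\e_{i-1,j}+\e_{j,i-1})\beta$. This lies in the Lie algebra and is strictly upper triangular modulo $\ell$. The sum of its superdiagonal entries is $\beta_{ji}+\beta_{i-1,j+1}$, which is congruent to $2\beta_{ji}$ if $i=j+1$ and to $\beta_{ji}$ otherwise. Take $(1+y)(1-y)^{-1}$.
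\end{proof}

\subsection{Eisenstein series}
Let $t_1,\dots,t_k$ and $t'_1,\dots,t'_{k'}$ be distinct real numbers of size at most $1/P$, and set
$$
\tau:=\tilde\pi|\cdot|^{it_1}\times\dots\times\tilde\pi|\cdot|^{it_k},\qquad\Pi:=\pi'|\cdot|^{it'_1}\times\dots\times\pi'|\cdot|^{it'_{k'}}.
$$
These are realized by Eisenstein series on $G_r$ and $G_m$. Their Whittaker coefficients are non-zero because the shifts are distinct \cite{Sh}. So every product of local Whittaker functions, almost all of them normalized and spherical, is the Whittaker function of an automorphic form. All estimates below are uniform in the shifts.

We choose Whittaker functions $W_q$ for $\Pi$. At $q\nmid P\ell_1\ell_2$ we take the normalized spherical vector, and at $\ell_1$ and $\ell_2$ the Gelfand-Graev vector. At infinity we take a fixed flat section, specified in \S3.

At $P$, Lemma 2 applies to $\Pi_P$ with $c=0$. It gives an equivariant map $f\mapsto W_f$ from $\mathcal T_m$ to $\mathcal W(\Pi_P)$ with $\|f-[W_f,\Phi_0]\|\ll P^{-\vartheta}\|f\|$. Apply this map to an orthonormal basis and rescale. We obtain a function $W_P$ with values in the space $\mathcal V$ of $\rho\cong\rho_m$ such that
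$$
W_P(gz)=\rho(z)^{-1}W_P(g)\quad(z\in G(\Z_P)),\qquad\int_{N_m\backslash A_m}\|W_P\|^2=1.
$$
Let $F_P$ be equal to $W_P$ on $N_ma_mG(\Z_P)$ and zero elsewhere. Its coordinates lie in $\mathcal T_m$ and
\begin{equation}\label{top}
\int_{N_m\backslash A_m}\|F_P\|^2\geqslant\tfrac12.
\end{equation}

Let $E$ be the $\mathcal V$-valued automorphic form with Whittaker function $W=\prod W_q$. Let $\|\nabla E\|^2$ be the sum of the squared norms of its derivatives along a basis of the Lie algebra of $G(\R)$. Let $\Theta_y(g)$ be the number of admissible $v\in\Lambda_g$ with $|v|\leqslant y$.

\begin{lemma}[Rankin-Selberg bound]
For $0<y\leqslant P^B$ we have
$$
\int(\|E\|^2+\|\nabla E\|^2)\,\Theta_y\lap y^m,\qquad\int_{\hgt\leqslant P}(\|E\|^2+\|\nabla E\|^2)\lap1.
$$
\end{lemma}

\begin{proof}
Let $z$ lie in the standard maximal compact subgroup. For fixed small $\varepsilon>0$,
\begin{equation}\label{RS}
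\int_{N_m(\A)\backslash A_m(\A)}\|W(gz)\|^2|\det g|^\varepsilon\,dg\ll P^{B\varepsilon}.
\end{equation}
Indeed, the unramified places contribute at most $\zeta(1+\varepsilon)^{m^2}$, as $\Pi$ is tempered. At $q=P,\ell_1,\ell_2$ we use the invariance of the norm and the bound $|\det g_q|\leqslant q^{m^2}$ on the support. The same estimate holds for derivatives.

If $\e_m$ is admissible at $z$, then $g\mapsto E(gz)$ is cuspidal on $A_m$ by Lemma 3(a). It is therefore given by its Whittaker expansion, and \eqref{RS} bounds the corresponding integral of $\|E(gz)\|^2$ over $A_m(\Q)\backslash A_m(\A)$. By unfolding and the Iwasawa decomposition, the primitive vectors contribute
$$
\ll\sup_z\int_{\substack{A_m(\Q)\backslash A_m(\A)\\|\det g|\geqslant y^{-m}}}\|E(gz)\|^2\frac{dg}{|\det g|}\lap y^m,
$$
where the supremum is over such $z$. Summing over multiples of primitive vectors gives the first bound. The second follows because $y^m\lap\Theta_y(g)$ when $y=P^2$ and $\hgt(g)\leqslant P$.
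\end{proof}

\subsection{Hecke operators attached to a subspace}
We consider $G(\Q)$-invariant functions $\phi(g,V)$ with values in $\mathcal V$, where $V$ is a proper non-zero subspace, and we use the norm $\|\phi\|^2=\int\sum_V\|\phi(g,V)\|^2dg$. We assume right invariance under the principal congruence subgroup of level $P\ell_1\ell_2$. Such a function has a Fourier expansion $\phi=\sum_\xi\phi_\xi$ along $U_V(\Q)\backslash U_V(\A)$.

Write $U_V$ additively, and let $U_{V,g}$ be the stabilizer of $\Lambda_g$ in $U_V(\Q)$. The length attached to $g$ gives a norm on $U_V(\R)$ and a dual norm $|\xi|$. These data are constant on $U_V(\A)$-orbits. We say that $q^i$ \emph{divides} $\xi$ at $g$ if $\xi$ is trivial on $q^{-i}U_{V,g}\otimes\Z_q$.

Let $Y<P^{1/2}$ be a fixed positive power of $P$ and let $\mathcal P$ be the set of primes in $(Y,2Y]$. For $q\in\mathcal P$, let $g^+$ be obtained by changing $g$ at $q$ so that $\Lambda_{g^+}=\Lambda_g+q^{-1}(\Lambda_g\cap V)$. Each $\Lambda_{g^+}$ arises from $q^{\dim U_V}$ lattices $\Lambda_g$. Hence
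$$
\mathsf V_q\phi(g,V):=q^{-\frac12\dim U_V}\phi(g^+,V)
$$
is an isometry. Let $\mathsf U_q$ be its adjoint.

\begin{lemma}
\begin{itemize}
\item[(a)] There are bounded numbers $c_{q,i}$, depending also on $\dim V$, such that $E=\sum_{1\leqslant i\leqslant2^m}c_{q,i}\mathsf U_q^iE$.
\item[(b)] The operator $\mathsf V_q$ commutes with $\phi\mapsto\phi_\xi$, and $\mathsf V_q^i\mathsf U_q^i$ is the projection onto the $\xi$ divisible by $q^i$.
\item[(c)] If $U_{V,g}$ is generated by elements of norm at most $P$, then a non-trivial $\xi$ occurring in $\phi$ is divisible by $\ll\log(P+|\xi|)$ primes of $\mathcal P$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $\mathsf U_q$ acts on the vectors of $\Pi_q$ fixed by a parahoric subgroup, a space of dimension $\binom m{\dim V}$. By the description of this space through the Jacquet module \cite{Ca}, its eigenvalues are monomials in the Satake parameters. They have modulus one, and Cayley-Hamilton gives (a). For (b), note that $g\mapsto g^+$ commutes with $U_V(\A)$ and that $\mathsf V_q^i\mathsf U_q^i$ is the average over $q^{-i}U_{V,g}\otimes\Z_q$. For (c), let $d$ be the product of the primes in question. The real component of $\xi$ is non-trivial but is trivial on $P\ell_1\ell_2d^{-1}U_{V,g}$, so $d\ll P^3|\xi|$.
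\end{proof}

\section{Initial reduction of the central value}

We express $L(s,\Pi\otimes\tilde\tau)$ as an integral over $A_m$. Let $J_j$ be the antidiagonal permutation matrix of size $j$ and put $J=\diag(1_r,J_{m-r})$. Let $g_0\in G(\A)$ have component $d_{\ell_1}$ at $\ell_1$ and $Jd_{\ell_2}^{-1}J_m$ at $\ell_2$. Its real component is any element of a small fixed neighbourhood of $1$ in $\mathrm O(m)$, and its other components are $1$.

At each place $q\neq P$ we choose a function $F_q$ on $A_m(\Q_q)$ which transforms on the left by $(N_m,\psi)$. Put $S=N_mG_r$. The function $F_q$ is supported on $S(\Q_q)\Omega_q$ for a compact set $\Omega_q$. For $b\in\Omega_q$, the function $h\mapsto F_q(hb)$ on $G_r(\Q_q)$ is a finite sum of functions
\begin{equation}\label{shape}
W'(h)\Phi(\e_rh)|\det h|^{(m-r)/2},\qquad W'\in\mathcal W(\tau_q).
\end{equation}
At every place, including $P$, set
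$$
Z_q(s):=\int_{N_m\backslash A_m}\langle W_q(gg_{0,q}),F_q(g)\rangle\,|\det g|^{s-1}\,dg.
$$
In the coordinates $g=hb$ the measure is $|\det h|^{r+1-m}dh\,db$. So for $q\neq P$ these are the integrals of \cite{JPSS}, with the extra weight $\bar\Phi$. At $P$, \eqref{top} gives $Z_P(s)=c_P\Delta_m^{s-1}$ with $c_P\asymp1$.

\emph{The primes $q\nmid P\ell_1\ell_2$.} Take $F_q$ right invariant under $\Omega_q=A_m(\Z_q)$, and let $W'$ be the normalized newvector. If $q\nmid M$, use \eqref{shape} with $\Phi$ the indicator function of $\Z_q^r$. If $q\mid M$, use \eqref{shape} with $\Phi$ the indicator function of $\e_r+M^k\Z_q^r$, and sum its distinct right translates under $G_r(\Z_q)$. In both cases, the explicit formula for the newvector \cite{Mat} and Cauchy's identity give $Z_q(s)=L_q(s,\Pi\otimes\tilde\tau)$.

At the three remaining places, $\Omega_q$ is a small neighbourhood of $1$ in the group of lower triangular elements of $A_m$ whose first $r$ rows are those of the identity. Its radius is $\ell_i^{-B}$ at $\ell_i$ and is fixed at infinity. We let $F_q(hb)$ be a single function \eqref{shape}, independent of $b\in\Omega_q$.

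\emph{The prime $\ell=\ell_1$.} Let $W'$ be the Gelfand-Graev vector of $\tau_\ell$ translated by the matrix $d_\ell$ of size $r$. Let $\Phi$ be the indicator function of $\e_r+\ell^r\Z_\ell^r$. By the support property in \S2.2, $Z_\ell(s)$ is a constant of size $\ell^{O(1)}$.

\emph{The prime $\ell=\ell_2$.} Let $W'$ be spherical. Let $\Phi$ be the indicator function of $\ell^{-B}\Z_\ell^r$, with $B$ so large that $\Phi=1$ on the support of the integrand. The functional equation of \cite{JPSS} relates $Z_\ell$ to the integral of the dual of $\overline{W'}$ against
$$
g\mapsto W_\ell(J_m{}^tg^{-1}Jg_{0,\ell})=W_\ell(J_m{}^t(gd_\ell)^{-1}J_m),
$$
over the matrices $g=\left(\begin{smallmatrix}h&0\\x&1\end{smallmatrix}\right)\in G_{m-1}$. This function is again a Gelfand-Graev vector translated by $d_\ell$, so the dual integral is constant. Hence $Z_\ell(s)$ is $\gamma_\ell(s,\Pi\otimes\tilde\tau)^{-1}$ times a constant of size $\ell^{O(1)}$.

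\emph{The real place.} The Rankin-Selberg integrals converge absolutely for $\Re s>1/2-\vartheta$, depend continuously on the shifts, and do not all vanish at $s=1/2$ (see \cite{Ja}). Choose flat sections $W_\infty$ and $W'$ with a non-zero integral when the shifts are zero. Choose $\Phi$ with $\hat\Phi$ smooth and compactly supported, and dilate it until it is close to $1$ on a large ball. If our neighbourhoods are small enough, then $Z_\infty(1/2)\gg1$.

Put $F=\prod F_q$ and $Z=\prod Z_q$. The function $L(s,\Pi\otimes\tilde\tau)$ is a product of $kk'$ shifts of $L(s,\pi\otimes\pi')$. It is entire for small $\delta$, since a pole would force $D=P^{n(1-1/e)}$. By \eqref{ranks} its conductor is at most $D^{km}\leqslant\Delta_m^2P^{km\delta}$. The local computations and the convexity bound now give
$$
\Delta_m^{-1/2}|L(\tfrac12,\Pi\otimes\tilde\tau)|\lap|Z(\tfrac12)|,\qquad Z(s)\lap P^{B\delta}(1+|s|)^B\quad(\Re s=\tfrac12\pm\tfrac\vartheta2).
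$$
Also $Z$ is holomorphic and of polynomial growth in $\tfrac12-\tfrac\vartheta2\leqslant\Re s\leqslant2$.

Let $R<P$ be a fixed positive power of $P$. Let $\Upsilon$ be smooth, equal to $0$ on $(0,1/2]$ and to $1$ on $[1,\infty)$. Put $\Upsilon_R(y)=\Upsilon(Ry)-\Upsilon(y/R)$ and
$$
\mathcal I:=\int_{N_m(\A)\backslash A_m(\A)}\langle W(gg_0),F(g)\rangle\,|\det g|^{-1/2}\,\Upsilon_R(|\det g|)\,dg.
$$
By Mellin inversion, $\mathcal I=\frac1{2\pi i}\int_{(1)}\tilde\Upsilon(u)(R^u-R^{-u})Z(\tfrac12+u)\,du$, where $\tilde\Upsilon$ decays rapidly and has a single pole, of residue $1$, at $u=0$. We move the two terms to $\Re u=-\vartheta/2$ and $\Re u=\vartheta/2$ respectively and obtain the following.

\begin{lemma}
We have $\Delta_m^{-1/2}|L(\tfrac12,\Pi\otimes\tilde\tau)|\lap|\mathcal I|+P^{B\delta}R^{-\vartheta/2}$.
\end{lemma}

\section{Reduction to transvections}

For $v\in\Lambda_g$, let $\mathsf p_v(g)$ be the projection onto the sum of the ranges of the $\mathsf p_{wv}(g)$, where $w$ is primitive and admissible, $vw=0$ and $|w|\leqslant R$. It is zero if there is no such $w$. Define
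$$
\mathfrak M:=\int\sum_v\|\mathsf p_v(g)E(g)\|^2\,dg,
$$
the sum being over primitive admissible $v$ with $|v|\leqslant R$.

\begin{lemma}
If $P^{k\delta}\leqslant R^{1/2}$, then the average of $|\mathcal I|$ over the real component of $g_0$ is $\lap R\,(P^{-\vartheta}+\mathfrak M^{1/2})$.
\end{lemma}

\begin{proof}
We first bring $F_P$ into the shape \eqref{shape}. Write $a_m=a_rb_0$. The first $r+1$ diagonal entries of $b_0$ all equal $P^{-c'}$, where $c'=(m-r)(1-1/e)$. Put $\Omega_P=b_0A_m(\Z_P)$. For $b\in\Omega_P$, the coordinates of
$$
f_b(h):=F_P(hb)|\det h|^{(r+1-m)/2}
$$
lie in $\mathcal T_r$, by (iii). Let $c$ be the number attached to $\tau_P$ in Lemma 2. It is an integer because $e\mid k$. Define $F'_P$ by replacing each $f_b$ with $f_b^{\tau_P,c}$.

This is well defined. Indeed, if two elements of $\Omega_P$ lie in the same coset of $S$, then the corresponding functions differ by a translation in $G_r(\Z_P)$, a constant, and a factor $\psi(\e_rhx)$ with $x\in\Z_P^r$. The last factor equals $1$, as $\e_rh$ is integral on all the supports. Moreover $F'_P(gz)=\rho(z)^{-1}F'_P(g)$ for $z\in A_m(\Z_P)$, and $|\det|\leqslant P^B$ on the support of $F'_P$. By Lemma 2, $F_P-F'_P$ has norm $O(P^{-\vartheta})$ on $N_m\backslash A_m$.

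Put $F'=F'_P\prod_{q\neq P}F_q$. As in \eqref{RS}, Rankin's trick and the bound $L(1+\varepsilon,\pi\otimes\tilde\pi)\lap1$ of \cite{Li} give
\begin{equation}\label{Fnorm}
\int\|F'\|^2\lap1,\qquad\int\|F-F'\|^2\lap P^{-2\vartheta},
\end{equation}
where both integrals are over the part of $N_m(\A)\backslash A_m(\A)$ with $|\det|\geqslant1/2R$. Replacing $F$ by $F'$ therefore changes $\mathcal I$ by $\lap RP^{-\vartheta}$. The new integral equals
$$
\int_{A_m(\Q)\backslash A_m(\A)}\langle E(gg_0),\mathbf F(g)\rangle\,|\det g|^{-1/2}\,\Upsilon_R(|\det g|)\,dg,
$$
where
$$
\mathbf F(g):=\sum_{\gamma\in S(\Q)\backslash A_m(\Q)}\mathbf F_S(\gamma g),\qquad\mathbf F_S(g):=\sum_{\gamma\in N_r(\Q)\backslash G_r(\Q)}F'(\gamma g).
$$
The first sum is locally finite. The function $\mathbf F$ is an iterated Fourier series, so by Parseval it satisfies the first bound in \eqref{Fnorm}.

We claim that $\mathbf F(g)$ lies in the range of $\mathsf p_{\e_m}(gg_0)$ when $|\det g|\leqslant R$. It suffices to prove this for $\mathbf F_S$. Write $g=uhb$ with $b\in\prod\Omega_q$, $h\in G_r(\A)$ and $u$ in the unipotent radical of $S(\A)$. Let $x\in\A^r$ consist of the first $r$ entries of column $r+1$ of $u$. Each coordinate of $\mathbf F_S(g)$ is a finite linear combination of sums
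$$
\sum_{\gamma\in N_r(\Q)\backslash G_r(\Q)}W'(\gamma h)\Phi(\e_r\gamma h)\psi(\e_r\gamma x).
$$
Let $E'$ be the Eisenstein series with Whittaker function $W'$, and group the terms according to $\nu=\e_r\gamma$. If $\Phi(\nu h)\neq0$, then our choice at $\ell_1$ and Lemma 3(a) show that the constant terms of $E'$ along subspaces containing $\nu$ vanish. The terms $W'(\gamma h)$ with this $\nu$ therefore add up to $E'(h)$. Since $\Phi(0)=0$, Poisson summation turns the sum into
$$
E'(h)\sum_{\nu\in\Q^r}\Phi(\nu h)\psi(\nu x)=\frac{E'(h)}{|\det h|}\sum_{y\in\Q^r}\hat\Phi(h^{-1}(x+y)).
$$

Suppose that $\mathbf F_S(g)\neq0$, and let $y$ give a non-zero term. Let $w$ be the rational column vector with entries $(-y,1,0,\dots,0)$. Then $bg^{-1}w$ has entries $(-h^{-1}(x+y),1,0,\dots,0)$. From the supports of the functions $\hat\Phi$ we find
$$
\prod_{q\leqslant\infty}\|g_q^{-1}w\|_q\lap M^kP^{c-c'}=D^kP^{-m(1-1/e)}\leqslant P^{k\delta}.
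$$
So the primitive multiple of $w$ in $\Lambda^*_{gg_0}$ has length $\lap R^{1/m}P^{k\delta}$, which is at most $R$. At $\ell_2$ the vector $g^{-1}w$ is very close to ${}^t\e_{r+1}$, and $g_0^{-1}\,{}^t\e_{r+1}$ is a multiple of ${}^t\e_1$. So that primitive multiple is admissible.

Since $m\geqslant r+3$, the last two entries of $w$ vanish. Hence the matrices $1+tw\e_m$ with $t\in\Q_P$, and their conjugates under $G_r(\Q)$, lie in the kernel of $\psi$ on $N_m$. Thus $\mathbf F_S$ is left invariant under them. By equivariance on the right, $\mathbf F_S(g)$ is fixed by $\mathsf p_{w\e_m}(gg_0)$. This proves the claim.

We may now replace $E$ by $\mathsf p_{\e_m}E$ in the integral and apply Cauchy-Schwarz. The primitive multiple of $\e_m$ at $gg_0$ is admissible and has length $\lap R^{1/m}$. Averaging over $g_0$ and folding as in Lemma 4 gives the bound $\lap R\,\mathfrak M^{1/2}$.
\end{proof}

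\section{Proof of Theorem 1}

We show that $\mathfrak M\lap R^{-4}$ when $R$ is a sufficiently small power of $P$. Put $Y=R^{m+4}$ and $R_1=Y^{B_1}$, with $B_1$ a large constant. We split $\mathfrak M$ at $\hgt(g)=R_1$.

\subsection{Treatment of the cusp}
Call a pair $(g,V)$ \emph{$T$-deep} if $V$ is admissible and $\Lambda_g\cap V$ is generated by vectors of length at most $T^{-1}\min(1,\lambda)$, where $\lambda$ is the first minimum of $\Lambda_g/(\Lambda_g\cap V)$. This condition is $U_V(\A)$-invariant. For $T>1$ and a given $g$ there are fewer than $m$ such $V$, since each is spanned by the lattice vectors below some length.

Let $T=Y^{2^m+2}$. Suppose that $\hgt(g)>R_1$ and that some admissible $w$ has $|w|\leqslant R$. The first minimum of $\Lambda_g$ is $\ll R_1^{-1/m}$. So there is a first place at which two consecutive minima have ratio at least $T^2$, and the minima before it are less than $T^{-2}$. The corresponding vectors span a subspace $V$. They are annihilated by $w$, because their pairings with $w$ are integers of absolute value less than one. Thus $(g,V)$ is $T$-deep. The contribution of the cusp to $\mathfrak M$ is therefore at most
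$$
\mathfrak M_\infty:=\int\sum_{V:\ T\text{-deep}}\Theta_R(g)\|E(g)\|^2\,dg.
$$

If $(g,V)$ is $Y$-deep, then $U_{V,g}$ is generated by elements of norm $\ll1/Y$. Hence $\Theta_y(ug)\leqslant\Theta_{2y}(g)$ for all $u\in U_V(\A)$. So the average $\bar\Theta_y$ of $\Theta_y$ over $U_V(\Q)\backslash U_V(\A)$ satisfies $\Theta_y\leqslant\bar\Theta_{2y}\leqslant\Theta_{4y}$.

Let $q\in\mathcal P$ and $i\leqslant2^m$, and let $g'$ be obtained from $g$ by $i$ applications of $g\mapsto g^+$. Suppose that $(g',V)$ is $T$-deep. Then $(g,V)$ is $Y$-deep, and $\Lambda_g$ has index $\asymp Y_i:=Y^{i\dim V}$ in $\Lambda_{g'}$. Any vector of $\Lambda_{g'}$ can be moved into $\Lambda_g$ by adding one of $O(Y_i)$ vectors of $\ell_1(\Lambda_{g'}\cap V)$, each of length at most $1$. Therefore
$$
\bar\Theta_{2R}(g')\ll Y_i\,\bar\Theta_{y_i}(g),\qquad y_i:=10R\,Y_i^{-1/m}.
$$

Now replace $\Theta_R$ by $\bar\Theta_{2R}$ in $\mathfrak M_\infty$, insert Lemma 5(a), and apply the isometry $\mathsf V_q^i$. By Lemma 5(b), for each $q\in\mathcal P$,
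$$
\mathfrak M_\infty\ll\sum_i\int\sum_{V:\ Y\text{-deep}}Y_i\,\bar\Theta_{y_i}(g)\sum_{\xi:\ q\mid\xi}\|E_\xi(g)\|^2\,dg.
$$
The trivial character does not occur, by Lemma 3(a). We sum over $q$ and use Lemma 5(c), Parseval and Lemma 4 to get
$$
|\mathcal P|\,\mathfrak M_\infty\lap\max_{i,\,\dim V}Y_i\int\Theta_{2y_i}\,(\|E\|^2+\|\nabla E\|^2)\lap R^m.
$$
Hence $\mathfrak M_\infty\lap R^m/Y=R^{-4}$.

\subsection{Treatment of the bulk}
For fixed $v$ the projections $\mathsf p_{wv}$ commute, so $\|\mathsf p_vE\|^2\leqslant\sum_w\|\mathsf p_{wv}E\|^2$. Each $wv$ here is an $R_1$-transvection. By Theorem 2, the region $\hgt(g)\leqslant R_1$ contributes $O(R_1^{-1})$ to $\mathfrak M$ once $R$ is a small enough power of $P$.

Fix such an $R$, with $R^2\leqslant P^\vartheta$. Lemmas 6 and 7 give
$$
|L(\tfrac12,\Pi\otimes\tilde\tau)|\lap\Delta_m^{1/2}\big(P^{B\delta}R^{-\vartheta/2}+R^{-1}\big).
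$$
As the shifts tend to zero, the left side tends to $|L(\tfrac12,\pi\otimes\pi')|^{kk'}$. By \eqref{ranks}, $\Delta_m^{1/2}=(P^{\kappa n'/4})^{kk'}$. Taking $\delta$ sufficiently small completes the proof of Theorem 1.

\section{Proof of Theorem 2}

We will show that if part of $E$ is fixed by some transvections of small height, then part of $E$ is fixed by a set of transvections which generates a larger Lie algebra. This cannot continue indefinitely.

Let $R_*=P^{\alpha_*}$, with $\alpha_*>0$ sufficiently small in terms of $m$. If $\hgt(g)\leqslant R\leqslant R_*$, then in a reduced basis of $\Lambda_g$ the $R$-transvections are integer matrices with entries at most $R^B$. The same is true of anything obtained from them by a bounded number of operations of linear algebra. In particular, a non-zero determinant formed from such data is not divisible by $P$.

\subsection{Commuting projections}

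\begin{lemma}[{\cite[Theorem 3.2]{CRSV}}]
Let $p_1,\dots,p_N$ be orthogonal projections on a finite-dimensional Hilbert space with $\|[p_i,p_j]\|\leqslant\epsilon\leqslant1/(32N)$ for all $i,j$. Then there are commuting orthogonal projections $p'_i$ with $\|p_i-p'_i\|\leqslant8N\epsilon$.
\end{lemma}

Consider two transvection groups $1+twv$ and $1+tw'v'$ over $\F_P$. They commute if $vw'=v'w=0$. They generate a Heisenberg group if exactly one of these pairings vanishes, and $\mathrm{SL}_2(\F_P)$ if neither does. In an irreducible representation of either group of dimension greater than one, the product of the two projections onto fixed vectors has norm at most $P^{-1/2}$. This is immediate for the Heisenberg group and is the evaluation of Gauss sums for $\mathrm{SL}_2$. Therefore $\|[\mathsf p_X,\mathsf p_{X'}]\|\leqslant2P^{-1/2}$.

Let $\hgt(g)\leqslant R_*$. There are at most $P^{1/10}$ $R_*$-transvections at $g$, and their reductions $\bar X$ are distinct up to scalars. Lemma 8 gives commuting projections $\mathsf p'_X(g)$ with
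\begin{equation}\label{close}
\|\mathsf p_X(g)-\mathsf p'_X(g)\|\leqslant P^{-1/3}.
\end{equation}
We choose them to depend only on the set of reductions. Their joint eigenspaces are indexed by the set $\mathcal X$ of those $X$ for which the eigenvalue is $1$. For a property $\mathcal A$ of $\mathcal X$, let $\mathsf q_g(\mathcal A)$ be the projection onto the eigenspaces with that property.

Let $\mathfrak h_R$ be the Lie algebra generated by the $R$-transvections in $\mathcal X$, and put
$$
\mu_j(R):=\int_{\hgt(g)\leqslant R}\|\mathsf q_g(\dim\mathfrak h_R\geqslant j)E(g)\|^2\,dg.
$$
By \eqref{close} and Lemma 4, the integral in Theorem 2 is $\lap R^B(\mu_1(R)+P^{-2/3})$. Also $\mu_{m^2}=0$. It is therefore enough to prove the following.

\begin{lemma}
There is a constant $B_2$ such that, for $j\geqslant1$ and for sufficiently small fixed positive powers $R$ and $Y$ of $P$ with $Y\geqslant R^{B_2}$,
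$$
\mu_j(R)\lap Y^{-1}+Y^{B_2}\mu_{j+1}(Y^{B_2}).
$$
\end{lemma}

Indeed, descending induction on $j$ then gives $\mu_j(R)\ll R^{-C}$ for every $C$, provided $R$ is a small enough power of $P$ in terms of $C$. The rest of this section proves Lemma 9.

\subsection{Lie algebras generated by transvections}
Let $\hgt(g)\leqslant R$, and let $\mathfrak h=\mathfrak h_R\neq0$ belong to a non-zero eigenspace. We attach to $\mathfrak h$ a set $\mathcal S(\mathfrak h)$ with between $1$ and $m$ elements. It depends only on $\mathfrak h$, and does so $G(\Q)$-equivariantly.

Suppose first that $\mathfrak h$ acts reducibly on $\Q^m$. If the associative algebra which it generates has a non-zero radical $\mathfrak r$, let $\mathcal S(\mathfrak h)=\{\Q^m\mathfrak r\}$. Otherwise let $\mathcal S(\mathfrak h)$ be the set of isotypic components of $\Q^m$. These are proper subspaces, because a generator of rank one forces some simple summand to have multiplicity one. Each of them is either the common kernel of the generators $wv$, or the submodule generated by one of the $v$. So in all cases, each $V\in\mathcal S(\mathfrak h)$ has a basis of size at most $R^B$, and so has $U_{V,g}$. Each is admissible, since an invariant subspace either contains $v$ or is annihilated by $w$.

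Suppose next that $\mathfrak h$ acts irreducibly. Its commutant preserves the line $\Q v$, so the action is absolutely irreducible and $\mathfrak h\subset\mathfrak{sl}_m$ is semisimple. An irreducible semisimple Lie algebra normalized by a transvection is $\mathfrak{sl}_m$ or $\mathfrak{sp}(\omega)$ for a non-degenerate alternating form $\omega$ \cite[Theorem 1.5]{Ka}. In the symplectic case let $\mathcal S(\mathfrak h)=\{\Q\omega\}$. The multiple of $\omega$ which is primitive on $\Lambda_g$ has discriminant at most $R^B$.

The case $\mathfrak h=\mathfrak{sl}_m$ does not occur. If it did, we could choose a basis $X_1,\dots,X_{m^2-1}$ of $\mathfrak h$ among the conjugates of the generators $X$ by words of bounded length in the $1\pm X$. It remains a basis modulo $P$. By \eqref{close}, a unit vector $x$ in the eigenspace is fixed up to $O(P^{-1/3})$ by every product $\prod_i(1+t_i\bar X_i)$. This product map has bounded degree and invertible differential at $0$, so its image contains $\gg P^{m^2-1}$ elements. But by Schur orthogonality,
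$$
\sum_{z\in G(\F_P)}|\langle\rho(z)x,x\rangle|^2\ll P^{m^2}/\Delta_m\leqslant P^{m^2-2},
$$
a contradiction.

Let $s$ run either over subspaces or over lines of symplectic forms. Define
$$
\phi(g,s):=\mathsf q_g\big(\dim\mathfrak h_R=j,\ s\in\mathcal S(\mathfrak h_R)\big)E(g)
$$
for $\hgt(g)\leqslant R$, and $\phi(g,s):=0$ otherwise. With the inner product $\int\sum_s$, put
$$
\nu:=\|\phi\|^2=\langle\phi,E\rangle\lap1.
$$
The difference $\mu_j(R)-\mu_{j+1}(R)$ is at most the sum of the two values of $\nu$. Like $E$, the function $\phi$ has level $P\ell_1\ell_2$ and transforms by $(I,\chi)$ at $\ell_1$ and $\ell_2$.

\subsection{Amplification}
In each of the two cases we construct a function $\Psi(g,s)$ with
\begin{equation}\label{amp}
\langle\Psi,E\rangle=|\mathcal P|\,\big(\nu+O(P^{-1/2})\big),\qquad\|\Psi\|^2\lap Y\nu.
\end{equation}

\emph{Subspaces.} Let $\phi^\flat$ be the right convolution of $\phi$ with a smooth probability density on $G(\R)$ of width $1/P$. Lemma 4 gives $\langle\phi^\flat,E\rangle=\nu+O(P^{-1/2})$. Also $\|\phi^\flat\|^2\leqslant\nu$ and $\|\nabla\phi^\flat\|^2\ll P^2\nu$. Put
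$$
\Psi:=\sum_i\sum_{q\in\mathcal P}\overline{c_{q,i}}\,\mathsf V_q^i\phi^\flat.
$$
The first part of \eqref{amp} follows from Lemma 5(a). The trivial character does not occur in $\phi^\flat$, by Lemma 3(a). So by Lemma 5(b) and (c), only $O(\log(P+|\xi|))$ primes contribute to each $\Psi_\xi(g,V)$. Cauchy-Schwarz gives
$$
\|\Psi\|^2\ll|\mathcal P|\int\sum_V\sum_\xi\log(P+|\xi|)\,\|\phi^\flat_\xi(g,V)\|^2\,dg\lap Y\nu.
$$

\emph{Symplectic forms.} The Satake parameters of $\pi'_q$ have modulus one. By Newton's identities, one of their first $n'$ power sums is $\gg1$. As the shifts are tiny, the same power sum is $\gg1$ for $\Pi_q$. Let $\mathsf T_q$ be the spherical Hecke operator with this power sum as its Satake transform, divided by its eigenvalue, so that $\mathsf T_qE=E$. Put
$$
\Psi:=\sum_{q\in\mathcal P}\mathsf T_q^*\phi.
$$
The first part of \eqref{amp} is clear.

Since $Y\geqslant R^{B_2}$, the lattices in the support of $\phi(\,\cdot\,,\Q\omega)$ are self-dual for a multiple of $\omega$ at every $q\in\mathcal P$. The relative index of two such lattices at $q$ is a power of $q^{m/2}$. But $\mathsf T_q$ changes the index by $q^{\pm i}$ with $1\leqslant i\leqslant n'<m/2$. So the functions $\mathsf T_q^*\phi$ have disjoint supports, and it remains to show that $\langle\mathsf T_q\mathsf T_q^*\phi,\phi\rangle\ll\nu$.

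Take $\omega$ to be the standard form. We may regard $\phi$ as a spherical vector in the unitary representation of $\Sp_m(\Q_q)$ on the square-integrable functions on
$$
\R_{>0}\,\mathrm{GSp}_m(\Q)\backslash\big(\mathrm{GSp}_m(\Q_q)\times G(\A^{(q)})\big),
$$
where $\A^{(q)}$ omits the place $q$. By strong approximation, the invariant vectors are left invariant under $\Sp_m(\A)$. So $\phi$ is orthogonal to them, by Lemma 3(b).

Let $\mu_1\geqslant\dots\geqslant\mu_{m/2}\geqslant0$ be bounded integers, and consider the double coset of $\Sp_m(\Z_q)$ with elementary divisors $q^{\pm\mu_i}$. It contains $\ll\prod_iq^{(m+2-2i)\mu_i}$ cosets. The kernel of $\mathsf T_q\mathsf T_q^*$ is $\ll\prod_iq^{-(m+1-2i)\mu_i}$ on it, because its Satake transform has bounded degree and coefficients. Finally, Oh's bound \cite[Theorem 1.1]{Oh} states that for $m\geqslant4$, in any unitary representation without invariant vectors, the matrix coefficient of a spherical unit vector at this double coset is $\ll\prod_i(1+\mu_i)q^{-\mu_i}$. The product of these three bounds is $O(1)$. Only self-dual lattices contribute to $\langle\mathsf T_q\mathsf T_q^*\phi,\phi\rangle$, so it is a sum over boundedly many such double cosets. This proves \eqref{amp}.

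\subsection{Growth of the Lie algebra}
In both cases, $\Psi(g,s)$ is a weighted average of values $\phi(g',s)$, and the operator with the absolute values of the weights has norm at most $Y^B$. The point $g'$ differs from $g$ only at infinity, by a bounded element, and at one prime of $\mathcal P$, by a bounded power of that prime. Take $R'=Y^B$ with $B$ large enough. Then $\hgt(g)\leqslant R'$, and every $R$-transvection $X$ at $g'$ is an $R'$-transvection at $g$. Moreover $\mathsf p_X(g)=\mathsf p_X(g')$, because $g_P=g'_P$.

Let $\mathcal A_s$ be the property that $\mathcal X$ contains $R'$-transvections generating a Lie algebra $\mathfrak h$ of dimension $j$ with $s\in\mathcal S(\mathfrak h)$. The vector $\phi(g',s)$ is an orthogonal sum of at most $R^B$ pieces. Each piece is fixed by the $\mathsf p'_X(g')$ for some set of at most $m^2$ generators of such an $\mathfrak h$. Applying \eqref{close} at both $g'$ and $g$, we see that
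$$
\int\sum_s\|(1-\mathsf q_g(\mathcal A_s))\Psi(g,s)\|^2\,dg\lap Y^BP^{-2/3}.
$$

For each $g$, at most $Y^B$ values of $s$ occur. If $\mathcal A_s$ holds and $\dim\mathfrak h_{R'}\leqslant j$, then $s\in\mathcal S(\mathfrak h_{R'})$, which leaves at most $m$ values of $s$. Hence, by Lemma 4,
$$
\int_{\hgt(g)\leqslant R'}\sum_s\|\mathsf q_g(\mathcal A_s)E(g)\|^2\,dg\lap1+Y^B\mu_{j+1}(R').
$$
We combine these two estimates with \eqref{amp} and Cauchy-Schwarz. When $Y$ is a small enough power of $P$, the result is
$$
Y\nu\lap(Y\nu)^{1/2}\big(1+Y^B\mu_{j+1}(R')\big)^{1/2}+1.
$$
Thus $\nu\lap Y^{-1}+Y^B\mu_{j+1}(R')$. This proves Lemma 9, and with it Theorem 2.

\end{document}
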